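\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\s}{\mathfrak{s}}

\title[Exotic smooth structures on open 4-manifolds]{Exotic smooth structures on orientable open 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57R55. Secondary: 57K41, 57K43}
\keywords{Open 4-manifolds; exotic smooth structures; symplectic caps}

\begin{document}

\begin{abstract}
We prove that every orientable open topological 4-manifold has at least two non-diffeomorphic smooth structures. No assumption is made on the homology, the fundamental group or the ends. To show this, we embed every such manifold topologically in a symplectic 4-manifold that is exhausted by weakly convex domains. As corollaries, we obtain infinitely many smooth structures when there are infinitely many ends, and uncountably many when there are uncountably many ends.
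\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}
Quinn~\cite{Qu82} proved that every open topological 4-manifold can be smoothed, and Taubes~\cite{Ta87} proved that $\R^4$ can be smoothed in uncountably many ways. It has long been asked whether all open 4-manifolds behave like $\R^4$ in this respect. Even the following weakest form of the question has remained unanswered (see \cite{Go17} for background).

\begin{problem}\label{intro:problem}
Does every open topological 4-manifold admit two smooth structures that are not diffeomorphic?
\end{problem}

Here a manifold is called \textit{open} if it is connected, non-compact and has no boundary. All manifolds are second countable.

The answer is known to be affirmative for many classes of manifolds. Gompf~\cite{Go93} found uncountably many smooth structures on the complement of a point in any 4-manifold. Bi\v{z}aca and Etnyre~\cite{BE98} found infinitely many when some end is topologically collared and only finitely many ends are homeomorphic to it. Taylor~\cite{Tay97} treated further manifolds under finiteness conditions. Using Stein structures, Gompf~\cite{Go17} settled the problem for interiors of possibly infinite handlebodies with handles of index at most two, and for various other families. To the best of our knowledge, each earlier result restricts the ends, the homology or the handle structure. Such restrictions matter because a smooth structure with infinitely many $S^2\times S^2$ summands can absorb the exotic $\R^4$'s that one would like to add to it.

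In this paper, we solve Problem~\ref{intro:problem} for all orientable manifolds.

\begin{theorem}\label{intro:thm:two}
Every orientable open topological 4-manifold admits at least two non-diffeomorphic smooth structures.
\end{theorem}

In fact, the exotic behavior can be placed at any closed set of ends.

\begin{theorem}\label{intro:thm:ends}
Let $X$ be an orientable open topological 4-manifold. To each closed subset $A$ of the space of ends of $X$, one can assign a smooth structure $X_A$ on $X$ so that every diffeomorphism $X_A\to X_{A'}$ carries $A$ onto $A'$.
\end{theorem}

\begin{corollary}\label{intro:cor:ends}
An orientable open topological 4-manifold with $k$ ends admits at least $k+1$ pairwise non-diffeomorphic smooth structures. It admits infinitely many if it has infinitely many ends, and uncountably many if it has uncountably many ends.
\end{corollary}

We distinguish smooth structures by adapting the method that Kato, Nakamura and Yasui~\cite{KNY} applied to the simple type conjecture. To constrain a 4-manifold, they add a $K3$ surface to it in a way that keeps a Seiberg--Witten type invariant non-zero. They then join a surface in the given manifold to a surface in the $K3$ surface, and contradict the adjunction inequality. We add a knotted version of the nucleus of the $K3$ surface instead, and conclude that a certain knot trace does not embed in any weakly convex symplectic 4-manifold (Theorem~\ref{proof:thm:trace}). It is easy to find a smooth structure on $X$ that contains this trace. The main task is therefore to find one to which the constraint applies.

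\begin{theorem}\label{intro:thm:convex}
Every oriented open topological 4-manifold is orientation-preservingly homeomorphic to an open subset of a symplectic 4-manifold that is exhausted by compact connected domains with non-empty weakly convex boundary.
\end{theorem}

For interiors of handlebodies with handles of index at most two, this follows from the Stein smoothings of Gompf~\cite{Go98}. In general the symplectic manifold cannot be Stein, since a Stein surface contains no non-separating closed hypersurface. Another close result is due to Mukherjee~\cite{Mu}, who embedded every closed oriented 3-manifold topologically in a symplectic 4-manifold. We derive Theorem~\ref{intro:thm:convex} from a result on compact manifolds, which constructs symplectic caps of a prescribed homeomorphism type up to a simply connected summand, for an arbitrary fundamental group. See Theorem~\ref{proof:thm:cap}.

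\begin{remark}
Our arguments do not cover non-orientable manifolds. They also do not decide whether every orientable open 4-manifold with finitely many ends has infinitely many smooth structures.
\end{remark}

\section{Proofs}
From now on, manifolds are smooth and oriented, and embeddings preserve orientations, unless we say otherwise. We write $\overline{X}$ for $X$ with the opposite orientation. Contact structures are positive and cooriented, and $\s_\xi$ denotes the spin$^c$ structure of an oriented plane field $\xi$ on a 3-manifold.

\subsection{Knot traces in weakly convex 4-manifolds}
Let $(U,\omega)$ be a symplectic 4-manifold, and let $Y$ be a compact union of components of $\partial U$. We say that $Y$ is \textit{weakly convex} if it is equipped with a contact structure $\xi$ satisfying $\omega|_\xi>0$. In this case $\s_\xi$ is the restriction of the canonical spin$^c$ structure of $\omega$. We use the following known results.

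\begin{theorem}\label{proof:thm:known}
Let $(Y,\xi)$ be weakly convex in $(U,\omega)$.
\begin{enumerate}
\item \textup{(Eliashberg, Weinstein; see \cite[Section 5]{Et06})} Attach to $Y$ a 1-handle, or a 2-handle along a Legendrian knot with framing one less than the contact framing. Then $\omega$ extends symplectically over the handle. The new boundary is weakly convex for the contact structure given by contact connected sum or Legendrian surgery.
\item \textup{(\cite[Theorem 1.1]{El04})} Attach a 2-handle with the page framing along the connected binding of an open book supporting $\xi$. Then $\omega$ extends to a symplectic form that is positive on the fibers of the new boundary, which is a surface bundle over $S^1$.
\item \textup{(\cite{El04,Et04})} If $U$ is compact and $Y=\partial U$, then $U$ embeds in a closed symplectic 4-manifold.
\end{enumerate}
\end{theorem}

For a knot $K$ in $S^3$, let $T(K)$ be the 4-ball with a 2-handle attached along $K$ with framing zero. We begin with the obstruction.

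\begin{theorem}\label{proof:thm:trace}
Let $U$ be a compact connected symplectic 4-manifold with non-empty weakly convex boundary. If a knot $K$ has a Legendrian representative with Thurston--Bennequin number $1$, then $\overline{T(K)}$ does not embed in $U$.
\end{theorem}

\begin{proof}
Assume that $\overline{T(K)}$ lies in the interior of $U$. Let $G$ be obtained from $T(K)$ by attaching a $(-2)$-framed 2-handle along a meridian of $K$. The two handles give a basis $\alpha,\beta$ of $H_2(G;\Z)$ with $\alpha\cdot\alpha=0$ and $\alpha\cdot\beta=1$, so $b_2^+(G)=1$. Both handles are of the type in Theorem~\ref{proof:thm:known}(1). Hence the boundary sum $U\natural G\natural G$ has weakly convex boundary. After connecting its boundary components by 1-handles, we can embed it in a closed symplectic 4-manifold $Z$. Since $b_2^+(Z)\geq 2$, the Seiberg--Witten invariant of $Z$ is non-zero by Taubes~\cite{Ta94}.

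The manifold $Z$ contains disjoint copies of $\overline{T(K)}\subset U$ and $T(K)\subset G$, and hence their boundary sum. In this sum, a band sum of the cores of the two 2-handles is a disk bounded by the connected sum of $K$ and its reversed mirror image. That knot bounds a slice disk in the 0-handle. The two disks form an embedded sphere of self-intersection zero. Its intersection number with $\beta$ is $\pm1$, so its homology class is not torsion. By the adjunction result of Fintushel and Stern for spheres~\cite[Lemma 5.1]{FS95}, a closed 4-manifold with $b_2^+>1$ containing such a sphere has vanishing Seiberg--Witten invariant. This is a contradiction.
\end{proof}

\begin{remark}
(1) When $K$ is the right-handed trefoil, $G$ is the nucleus of the $K3$ surface. It takes the place of the $K3$ summand in \cite[Theorem 2.1]{KNY}. There the non-vanishing comes from the Bauer--Furuta invariant and requires conditions on the cohomology ring, which we are not able to impose. Here it comes from convexity.\\
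(2) The sphere in the proof is the one used by Yasui~\cite{Y19}. Closely related obstructions appear in \cite{IMT,MMP}, and Theorem~\ref{proof:thm:trace} itself may be known to experts.
\end{remark}

\subsection{Symplectic caps of prescribed topological type}
Our next goal is the following theorem.

\begin{theorem}\label{proof:thm:cap}
Let $(Y,\xi)$ be weakly convex in $(U,\omega)$, where $Y$ is non-empty and possibly disconnected. Let $D$ be a compact connected 4-manifold with $\partial D=\overline{Y}$, satisfying the following conditions.
\begin{itemize}
\item The class $[\omega|_Y]\in H^2(Y;\R)$ extends over $D$.
\item The spin$^c$ structure $\s_\xi$ extends over $D$.
\end{itemize}
Then there are a compact 4-manifold $D'$ with $\partial D'=\overline{Y}$ and a closed simply connected 4-manifold $N$ such that $\omega$ extends to a symplectic form on $U\cup_Y D'$, and $D'$ is homeomorphic to $D\#N$ relative to the boundary.
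\end{theorem}

We need two lemmas on achiral Lefschetz fibrations, in which critical points of both orientations are allowed (see \cite[Chapter 8]{GS99}). The first is modeled on work of Etnyre and Fuller~\cite{EF06}.

\begin{lemma}\label{proof:lem:lefschetz}
Let $(Y,\xi)$ be a closed connected contact 3-manifold, and let $D$ be a compact connected 4-manifold with $\partial D=\overline{Y}$. Suppose that $\pi_1(Y)\to\pi_1(D)$ is surjective and that $\s_\xi$ extends over $D$. Then, for some closed simply connected $N$, the manifold $H=\overline{D}\#N$ is an achiral Lefschetz fibration over the disk such that the boundary open book supports $\xi$, and all vanishing cycles are homologically non-trivial in the fiber.
\end{lemma}

\begin{proof}
Take a handle decomposition of $D$ relative to the boundary, with no 0-handle and one 4-handle. For each 1-handle, surjectivity gives a circle in the level above the 1-handles that runs once over this handle, misses the others, and is null-homotopic in $D$. Surgery on these circles changes $D$ by connected sums with $S^2$-bundles over $S^2$. It inserts a 2-handle along each circle, together with a 2-handle along its meridian, and the former handles cancel the 1-handles. Turning the result upside down, we see that $H_0=\overline{D}\#N_0$ is built from $B^4$ with 1- and 2-handles only, for some closed simply connected $N_0$.

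Since $H_0$ is homotopy equivalent to a 2-complex, an extension of $\s_\xi$ over $H_0$ is induced by an almost complex structure $J$. Choose an overtwisted contact structure $\zeta_0$ on $\partial B^4$ homotopic to the field of complex tangencies. By \cite[Theorem 13.2]{CE12}, an almost complex 4-dimensional cobordism with handles of index at most two and with overtwisted negative boundary has a Weinstein structure with the same handles, in the given homotopy class. Applying this to $H_0\setminus\operatorname{int}B^4$, we obtain a contact structure $\xi'$ on $Y$ with $\s_{\xi'}=\s_\xi$, which arises from $(S^3,\zeta_0)$ by 1-handles and Legendrian surgeries. The plane fields $\xi'$ and $\xi$ are homotopic outside a ball. By Eliashberg's classification~\cite{El89}, there are overtwisted structures $\zeta,\zeta'$ on $S^3$ such that $\xi'\#\zeta'$ is isotopic to $\xi\#\zeta$.

By Ding and Geiges~\cite{DG04}, any two contact structures on $S^3$ are related by contact $(\pm1)$-surgery on a Legendrian link. The trace of such a surgery is the connected sum of $S^3\times[0,1]$ with a closed simply connected manifold. We use this to pass from the standard structure on $S^3$ to $\zeta_0$. We use it twice more, inside balls of $Y$, to pass from $\xi'$ to $\xi'\#\zeta'$ and from $\xi\#\zeta$ to $\xi$. Each link can be moved off the earlier surgery tori by a Legendrian isotopy. Thus $(Y,\xi)$ is contact $(\pm1)$-surgery on a single Legendrian link $L$ in the standard contact boundary of $\natural_m S^1\times B^3$. The corresponding handlebody $H$ is diffeomorphic, relative to $Y$, to $\overline{D}\#N$ with $N$ closed and simply connected.

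Finally, $\natural_m S^1\times B^3$ has a Lefschetz fibration whose open book supports the standard contact structure and contains $L$ in a page, with page framing equal to contact framing. Its vanishing cycles and the components of $L$ can be taken homologically non-trivial in the page (see \cite{AO01,Pl04} and \cite[Sections 4 and 5]{Et06}). Contact $(\pm1)$-surgery on a component of $L$ adds a critical point of sign $\mp$, and the new open book supports the new contact structure. This gives the required fibration on $H$.
\end{proof}

The second lemma closes up such a fibration while keeping a map to its fundamental group. We write $t_c$ for the Dehn twist along a curve $c$.

\begin{lemma}\label{proof:lem:closed}
Let $H$ be an achiral Lefschetz fibration over a disk $\Delta$, whose fiber $P$ is connected with non-empty boundary and whose vanishing cycles are homologically non-trivial. Put $\pi=\pi_1(H)$. Then there are a closed surface $F\supset P$ with $F\setminus P$ connected, a one-holed torus $R\subset F\setminus P$, an achiral Lefschetz fibration $Z_0$ with fiber $F$ over a closed surface $\widehat B\supset\Delta$ of genus at least two, and a homomorphism $\Theta\colon\pi_1(Z_0)\to\pi$ with the following properties.
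\begin{enumerate}
\item $Z_0$ contains a product subbundle $\widehat B\times R$. All critical values lie in $\Delta$, and the part over $\Delta$ is $H\cup(\Delta\times(F\setminus\operatorname{int}P))$.
\item $\Theta$ is the identity on $\pi_1(H)$ and is trivial on $\pi_1(\widehat B\times R)$. The induced map sends $[Z_0]$ to $0\in H_4(\pi;\Z)$.
\item There is a finite set $\mathcal{C}$ of non-separating curves of $F$, disjoint from $R$, such that $\mathcal{C}$ and $\pi_1(R)$ normally generate the kernel of $\Theta$ on $\pi_1(F)$. For each $c\in\mathcal{C}$, the twist $t_c$ is a monodromy of the bundle over $\widehat B\setminus\operatorname{int}\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_1,\dots,c_n$ be the vanishing cycles, with signs $\epsilon_1,\dots,\epsilon_n$. Since $c_i$ is homologically non-trivial, some properly embedded arc $\delta_i\subset P$ crosses it exactly once. Choose also a system of arcs cutting $P$ into a disk. Each of these arcs doubles to a closed curve in the double $P\cup\overline{P}$. Remove from $\overline{P}$ two disks that miss all these curves, and insert a one-holed torus $R$ and a one-holed genus two surface $S_0$. Call the result $F$, and take the base point in $R$. Collapsing $R$ and $S_0$, and then folding, we obtain a surjection
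\[
\theta\colon\pi_1(F)\to\pi_1(P\cup\overline{P})\to\pi_1(P)\to\pi_1(P)/\langle\!\langle c_1,\dots,c_n\rangle\!\rangle=\pi .
\]
Let $\mathcal{C}$ consist of the four standard curves of $S_0$, the doubles of the cutting arcs, and the $c_i$. These curves are non-separating. Together with $\pi_1(R)$, they normally generate $\ker\theta$.

The curve $c_i$ and the double of $\delta_i$ meet once, and both lie in $\ker\theta$. Join a regular neighborhood of their union to $S_0$ by a band missing $R$. This gives a one-holed genus three surface $S_i\supset c_i$ on whose fundamental group $\theta$ is trivial. The mapping class group of $S_i$ relative to the boundary is perfect (see \cite[Theorem 5.1]{Ko02}). Writing $t_{c_i}^{-\epsilon_i}$ as a product of commutators in this group, we obtain an achiral Lefschetz fibration $Z_i$ with fiber $F$ over a closed surface. It is a product outside $S_i$, and it has exactly one critical point, with vanishing cycle $c_i$ and sign $\epsilon_i$. For $c\in\mathcal{C}$, let $Z_c$ be the $F$-bundle over the torus with monodromies $t_c$ and the identity.

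Let $Z_0$ be the fiber sum of all the $Z_i$ and $Z_c$, formed with the identity of $F$. Take $\Delta$ to be a neighborhood of arcs running from a common base point to the $n$ critical values, in the given order. Then (1) holds. Every monodromy is a product of twists along curves in $\ker\theta$ and their inverses, so it preserves $\theta$. The vanishing cycles also lie in $\ker\theta$. Therefore $\theta$ extends to a homomorphism $\Theta$ that is trivial on the section through the base point. This proves (3) and the first sentence of (2).

The restriction of $\Theta$ to $Z_i$ factors through the surface group $\pi_1(F)/\langle\!\langle\pi_1(S_i)\rangle\!\rangle$. Its restriction to $Z_c$ factors through $\pi_1(F)/\langle\!\langle c\rangle\!\rangle$, which is the free product of $\Z$ and a surface group. These groups have trivial $H_4$, so each summand represents zero in $H_4(\pi;\Z)$. The fiber sum is cobordant to the disjoint union of the summands through copies of $F\times(\text{3-dimensional 1-handle})$, and the maps to $K(\pi,1)$ extend over this cobordism. Hence $Z_0$ also represents zero.
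\end{proof}

\begin{proof}[Proof of Theorem~\ref{proof:thm:cap}]
We divide the proof into five steps.

\smallskip
\textit{Step 1. Reduction.} Choose disjoint proper arcs in $D$ that connect the boundary components and generate $\pi_1(D)$. Remove their neighborhoods from $D$, and attach them to $U$ as symplectic 1-handles. A second cohomology class or a spin$^c$ structure on $Y$ has at most one extension over 1-handles. Hence both hypotheses hold for the new boundary, and it suffices to prove the theorem there. We may thus assume that $Y$ is connected and that $\pi_1(Y)$ surjects onto $\pi=\pi_1(D)$.

Apply Lemmas~\ref{proof:lem:lefschetz} and~\ref{proof:lem:closed}. Put $B=\widehat B\setminus\operatorname{int}\Delta$, and write
\[
Z_0=H\cup_Y W\cup_V E .
\]
Here $E$ is the $F$-bundle over $B$, and $W$ is a collar of $Y$ with $\Delta\times(F\setminus\operatorname{int}P)$ attached along the neighborhood $\Delta\times\partial P$ of the binding.

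\smallskip
\textit{Step 2. Extension over $W$.} Since $F\setminus P$ is connected, $F$ is obtained from $P$ by attaching 1-handles and then one disk. Attaching a 1-handle to the page, with the monodromy extended by the identity, corresponds to attaching a symplectic 1-handle to the boundary. Attaching the disk corresponds to attaching a 2-handle along the binding with the page framing. By Theorem~\ref{proof:thm:known}(1) and (2), $\omega$ extends to a symplectic form $\Omega$ on $U\cup W$ that is positive on the fibers of $V$.

We claim that $[\Omega|_V]$ extends over $E$. By Poincar\'e--Lefschetz duality, it suffices to show that $\int_V\Omega\wedge x=0$ for all $x\in H^1(E;\R)$. Let $a,b$ be curves in the interior of $R$ that meet once. The restriction of $x$ to $F$ is invariant under the monodromy, so it vanishes on the curves of $\mathcal{C}$. By Lemma~\ref{proof:lem:closed}(3), $x$ is therefore a linear combination of classes of the following three kinds.
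\begin{itemize}
\item The duals of $B\times a$ and $B\times b$. For these, the integral is up to sign the area of $\partial\Delta\times a$ or $\partial\Delta\times b$. It is zero because these tori bound solid tori in $W$.
\item Classes $\Theta^*y$ with $y\in H^1(\pi;\R)=H^1(D;\R)$. These extend over $W$, so the integral equals $\int_Y\omega\wedge y$ by Stokes' theorem. It is zero because both $[\omega|_Y]$ and $y|_Y$ extend over $D$.
\item Classes pulled back from $B$. These vanish on $V$, since $\partial B$ is null-homologous in $B$.
\end{itemize}
This proves the claim. Let $w\in H^2(E;\R)$ be an extension. The intersection form on $H_2(B\times R;\R)=H_1(B;\R)\otimes H_1(R;\R)$ is non-degenerate. Adding to $w$ a combination of duals of tori in the interior of $B\times R$, we may therefore assume that $w$ vanishes on $B\times R$.

\smallskip
\textit{Step 3. Extension over $E$.} We follow Thurston~\cite{Th76}. Let $\omega_F$ be an area form on $F$ of total area $\langle w,[F]\rangle>0$. Since $\omega_F$ is exact on $R$, the class $w$ has a representative $\eta_0$ that equals $\omega_F$ on $B\times R$. Cover $B$ by contractible open sets $O_j$ with trivializations of $E$ extending the product $O_j\times R$, and let $\eta_j$ be the pull-back of $\omega_F$ to $O_j\times F$. Write $\eta_j-\eta_0=d\lambda_j$. The form $\lambda_j$ is closed on $O_j\times R$. As $H^1(F;\R)\to H^1(R;\R)$ is surjective, we may subtract a closed form so that $\lambda_j$ vanishes there. For a partition of unity $\{\rho_j\}$ on $B$, the form
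\[
\eta=\eta_0+d\Big(\sum_j\rho_j\lambda_j\Big)
\]
represents $w$, is positive on the fibers, and equals $\omega_F$ on $B\times R$. Adding a large area form of $B$, we obtain a symplectic form on $E$. It is a product form on $B\times R$, and its restriction to $V$ is $\eta|_V$.

Write $\eta|_V-\Omega|_V=d\lambda$, and let $\vartheta\colon V\to S^1$ be the fibration, oriented so that $d\vartheta\wedge\Omega|_V>0$. For large $\kappa$, the form
\[
\Omega|_V+d(t\lambda)+\kappa\,dt\wedge d\vartheta
\]
is symplectic on $[0,1]\times V$. It restricts to $\Omega|_V$ and $\eta|_V$ on the two boundary components. A symplectic form near a cooriented hypersurface is determined by its restriction and the orientation. We can thus insert this collar between $W$ and $E$ to obtain a symplectic form on $U\cup W\cup E$.

\smallskip
\textit{Step 4. The fundamental group.} Let $\gamma_1,\gamma_1',\dots,\gamma_h,\gamma_h'$ be a standard system of curves on $B$, where $h\geq2$, and let $a',b'$ be parallel copies of $a,b$. The tori
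\[
\gamma_1\times b,\quad \gamma_1'\times b',\quad \gamma_j\times a,\quad \gamma_j'\times a'\qquad(2\leq j\leq h)
\]
are disjoint, Lagrangian, and linearly independent in $H_2(B\times R;\R)$. By \cite[Lemma 1.6]{Go95}, a small perturbation of the symplectic form makes them all symplectic. Since they have dual classes in $B\times R$, the perturbation can be supported in the interior of $B\times R$.

The $K3$ surface has a symplectic form for which the regular fibers of two disjoint nuclei are symplectic (see \cite[Section 3]{Go95} and \cite[Section 3.1]{GS99}). At each of the above tori, take the symplectic sum with a $K3$ surface along the fiber of the first nucleus. Let $D_1$ be the manifold obtained from $W\cup E$ in this way. Then $U\cup D_1$ is symplectic, and $D_1$ contains a nucleus $Q$ with a symplectic regular fiber.

The complement of the fiber in the $K3$ surface is simply connected. Hence $\pi_1(D_1)$ is the quotient of $\pi_1(W\cup E)$ by the fundamental groups of the tori. Since $W$ is built on $V$ with handles of index two and three, $\pi_1(W\cup E)$ is generated by $\pi_1(F)$ and the loops of the section. The sums kill the loops of the section, as well as $a$ and $b$. It follows that $t_c(g)=g$ in $\pi_1(D_1)$ for all $g\in\pi_1(F)$ and $c\in\mathcal{C}$. Taking for $g$ a loop that crosses $c$ once, we see that $c$ is trivial in $\pi_1(D_1)$. By Lemma~\ref{proof:lem:closed}(3), we obtain a surjection
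\begin{equation}\label{eq:surjection}
\pi=\pi_1(F)/\ker\theta\longrightarrow\pi_1(D_1).
\end{equation}

On the other hand, $\Theta$ is trivial on the tori. It is therefore induced by a map $Z_0\to K(\pi,1)$ that is constant near them. Extending by a constant over the $K3$ pieces, we get a map
\[
f\colon H\cup_Y D_1\to K(\pi,1)
\]
that sends the fundamental class to the image of $[Z_0]$, which is zero. The composition of \eqref{eq:surjection} with $f_*$ is the identity. Hence $f$ induces isomorphisms on both $\pi_1(D_1)$ and $\pi_1(H)$.

\smallskip
\textit{Step 5. The homeomorphism type.} Add copies of $\CP$ and $\CPb$ to $D_1$ and $\overline{H}$, at least one to each, so that their signatures and Euler characteristics agree. This is possible because the signature and the Euler characteristic of $H\cup D_1$ have the same parity. Both manifolds then have normal 1-type $K(\pi,1)\times BSO$. By Step 4, their union along the boundary is zero in $\Omega_4(K(\pi,1))\cong H_4(\pi;\Z)\oplus\Z$. Under these conditions, Kreck's theorem~\cite[Theorem 2]{Kr99} states that the identity of the boundary extends to a diffeomorphism after connected sums with copies of $S^2\times S^2$. Recall that $\overline{H}$ is the connected sum of $D$ with a closed simply connected manifold. We thus have a diffeomorphism, relative to the boundary,
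\begin{equation}\label{eq:stable}
D_1\#p\,\CP\#q\,\CPb\cong D\#N_1
\end{equation}
for some $p,q$ and some closed simply connected $N_1$.

Choose an odd integer $m$ with $2m\geq p$ and $10m\geq q$. Let $D'$ be the symplectic sum of $D_1$ and the elliptic surface $E(m)$ along the fiber of $Q$. Then $\omega$ extends to a symplectic form on $U\cup D'$. This sum replaces $Q$ by a simply connected manifold $Q_m$ with the same homology sphere boundary, with $b_2=12m+2$ and with signature $-8m$. The intersection form of $Q_m$ is odd, since otherwise $Q_m\cup\overline{Q}$ would contradict Rokhlin's theorem. Therefore $Q_m$ and $Q\#2m\,\CP\#10m\,\CPb$ have isomorphic intersection forms. For simply connected smooth 4-manifolds with isomorphic forms and the same homology sphere boundary, the identity of the boundary extends to a homeomorphism (\cite{Fr82,Bo86}). Hence $D'$ is homeomorphic to $D_1\#2m\,\CP\#10m\,\CPb$ relative to the boundary. The theorem now follows from \eqref{eq:stable}.
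\end{proof}

\begin{remark}
Several devices in this proof are borrowed. Capping a mapping torus by means of commutators appears in \cite{El04,KM04}. Killing loops by sums along tori is due to Gompf~\cite{Go95}, and caps containing nuclei were used in \cite{EMM}. The additional point here is that the fundamental group and the class in $H_4(\pi;\Z)$ can be controlled at the same time, which determines the homeomorphism type up to a simply connected summand.
\end{remark}

\subsection{Weakly convex exhaustions}
To apply Theorem~\ref{proof:thm:cap}, we need hypersurfaces that are weakly convex from both sides.

\begin{lemma}\label{proof:lem:wall}
Let $Y$ be a closed connected 3-manifold, and let $\s$ be a spin$^c$ structure on $Y\times[-1,1]$. Then $C=(Y\times[-1,1])\#(S^2\times S^2)$ contains a closed connected hypersurface $M$ that separates the two boundary components and has a collar $[-1,1]\times M$ with a symplectic form $\omega$ satisfying the following conditions.
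\begin{itemize}
\item Each $\{t\}\times M$ is weakly convex as the boundary of either side.
\item $[\omega]$ extends to a class on $C$ that is supported in the interior.
\item The canonical spin$^c$ structure of $\omega$ extends to a spin$^c$ structure on $C$ that agrees with $\s$ near $\partial C$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a contact structure $\xi$ on $Y$ with $\s_\xi=\s|_Y$, and a supporting open book whose page $P$ has positive genus and connected boundary. Push the interior of a page from $Y\times\{0\}$ into $Y\times(0,1)$. Form the connected sum with $S^2\times S^2$ in $Y\times(0,1)$, and tube the pushed page to $S^2\times\{pt\}$. The resulting surface $P'\cong P$ meets a sphere $\Sigma=\{pt\}\times S^2$ transversely in one point.

Let $M$ be the upper boundary of the union of $Y\times[-1,0]$ and a tubular neighborhood of $P'$. Then $M=M_1\cup M_2$, where $M_1$ is the exterior of the binding in $Y$ and $M_2=P'\times S^1$. The normal framing of $P'$ induces the page framing of the binding. Hence the fibrations of $M_1$ and $M_2$ combine to a fibration $\vartheta\colon M\to S^1$ whose fiber is the double of $P$. The circle $\sigma=\Sigma\cap M$ is a section. We orient $\Sigma$ so that $\sigma$ meets the fibers positively.

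By Thurston's construction, the dual of $\sigma$ is represented by a closed 2-form $\omega_M$ on $M$ that is positive on the fibers. Put $\omega=\omega_M\pm dt\wedge d\vartheta$ on the collar, choosing the sign to give the orientation of $C$. Eliashberg and Thurston~\cite[Theorem 2.4.1]{ET98} proved that a smooth foliation other than the product foliation of $S^1\times S^2$ can be $C^0$-approximated by contact structures of either sign. Applied to the fibration, this gives the first condition. The second holds because $[\omega]$ is the restriction of the dual of $\Sigma$.

Extend $\s$ over $C$ using the spin structure of $S^2\times S^2$. The canonical spin$^c$ structure of $\omega$ restricts on $M$ to the structure $\s_M$ of the planes tangent to the fibers. On $M_1$ we have $\s\cong\s_M$, since there $\xi$ is homotopic to the planes tangent to the pages. On $M_2$, both structures have vanishing first Chern class, because both classes are pulled back from $P'\times D^2$. As $H^2(M_2;\Z)$ is torsion free, we have $\s\cong\s_M$ on $M_2$ as well. By the Mayer--Vietoris sequence, the difference $\s_M-\s|_M$ is dual to a 1-cycle on the torus $M_1\cap M_2$. The first homology of this torus is generated by $\sigma$ and by $\partial P$, and the latter is null-homologous in $M$. The difference is thus dual to $k\sigma$ for some integer $k$. Twisting $\s$ by $k$ times the dual of $\Sigma$ gives the third condition.
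\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:thm:convex}]
Let $X$ be the given manifold. Fix a smooth structure on $X$ (\cite{Qu82}) and a spin$^c$ structure $\s$. The latter exists on every oriented 4-manifold, compact or not, by a result of Teichner and Vogt (see \cite[Section 5.7]{GS99}). Using regular levels of a proper function, choose a locally finite family of disjoint closed connected hypersurfaces that cuts $X$ into compact pieces. Apply Lemma~\ref{proof:lem:wall} to a collar of each hypersurface.

We obtain a locally finite connected sum $X_1$ of $X$ with copies of $S^2\times S^2$, and a locally finite union $U\subset X_1$ of disjoint symplectic collars. The closure of $X_1\setminus U$ is a disjoint union of compact connected manifolds $D_i$ with non-empty boundary. The cohomology class and the canonical spin$^c$ structure of the symplectic form on $U$ both extend over $X_1$. Hence each $D_i$ satisfies the hypotheses of Theorem~\ref{proof:thm:cap}.

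Replace each $D_i$ by the cap $D_i'$ given by that theorem. The result is a connected non-compact symplectic 4-manifold $Z$. The middle levels of the collars cut $Z$ into compact pieces. Any connected union of finitely many of these pieces has non-empty weakly convex boundary, and such unions exhaust $Z$.

The homeomorphisms of Theorem~\ref{proof:thm:cap} are the identity on the boundaries. They therefore combine to a homeomorphism from $Z$ to a locally finite connected sum of $X$ with closed manifolds. In particular, $Z$ has an open subset homeomorphic to the complement in $X$ of a locally finite family of disjoint closed balls. Join these balls to infinity by a locally finite family of disjoint proper rays. A closed regular neighborhood of a ball together with its ray is a properly embedded half-space. Removing a locally finite family of disjoint such half-spaces does not change the diffeomorphism type of $X$. Thus $X$ is homeomorphic to an open subset of $Z$.
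\end{proof}

\subsection{Exotic smooth structures}
Let $K$ be the untwisted positive Whitehead double of the right-handed trefoil. This knot has a Legendrian representative with Thurston--Bennequin number $1$ (\cite{Ru95}). It is topologically slice, since its Alexander polynomial is trivial (\cite[Section 11.7]{FQ90}). The next lemma is the usual construction of an exotic $\R^4$ from such a knot (see \cite[Exercise 9.4.23]{GS99}).

\begin{lemma}\label{proof:lem:halfspace}
The closed half-space $\R^4_+$ has a smooth structure that is standard on the boundary and contains smooth copies of both $T(K)$ and $\overline{T(K)}$.
\end{lemma}

\begin{proof}
Since $K$ is topologically slice, $T(K)$ and $\overline{T(K)}$ embed topologically, with bicollared boundaries, in two disjoint balls in the interior of $\R^4_+$. The closure of their complement is a connected non-compact 4-manifold with boundary, so it is smoothable (\cite[Section 8.2]{FQ90}). Smooth structures on 3-manifolds are unique up to isotopy. We can therefore make this smoothing standard on $\partial\R^4_+$ and glue it to the given structures on the two traces.
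\end{proof}

\begin{definition}
An end of an oriented open smooth 4-manifold is \textit{wild} if every neighborhood of it contains smooth copies of both $T(K)$ and $\overline{T(K)}$.
\end{definition}

This notion does not depend on the orientation. Hence every diffeomorphism carries the set of wild ends onto the set of wild ends.

\begin{proof}[Proof of Theorem~\ref{intro:thm:ends}]
It suffices to construct $X_A$ so that its set of wild ends is $A$. Orient $X$, and let $X_\emptyset$ be the smooth structure induced by the embedding of Theorem~\ref{intro:thm:convex}. Every compact subset of $X_\emptyset$ lies in a compact connected symplectic 4-manifold with non-empty weakly convex boundary. By Theorem~\ref{proof:thm:trace}, $X_\emptyset$ contains no copy of $\overline{T(K)}$. In particular, it has no wild end.

Now suppose that $A$ is non-empty. Choose a sequence $e_1,e_2,\dots$ in $A$ in which each point of a countable dense subset of $A$ appears infinitely often. Let $L_1\subset L_2\subset\cdots$ be a compact exhaustion of $X$, and let $O_i$ be the component of $X\setminus L_i$ that is a neighborhood of $e_i$. In $X_\emptyset$, choose disjoint proper rays, the $i$-th of which lies in $O_i$ and tends to $e_i$. Thicken them to disjoint properly embedded half-spaces $\nu_i\subset O_i$. This family is locally finite. Define $X_A$ by giving each $\nu_i$ the smooth structure of Lemma~\ref{proof:lem:halfspace}.

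Every neighborhood of an end in $A$ contains some $O_i$, so the ends in $A$ are wild. Let $e$ be an end outside $A$. Since $A$ is closed, for large $n$ the component $O$ of $X\setminus L_n$ that is a neighborhood of $e$ is not a neighborhood of any end in $A$. Then $O$ misses $\nu_i$ for $i\geq n$, and it meets each of the remaining $\nu_i$ in a relatively compact set. A smaller neighborhood of $e$ therefore misses all the $\nu_i$. This neighborhood is an open subset of $X_\emptyset$, so $e$ is not wild.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:thm:two} and Corollary~\ref{intro:cor:ends}]
By Theorem~\ref{intro:thm:ends}, closed sets of ends that are not homeomorphic give smooth structures that are not diffeomorphic. If $X$ has at least $k$ ends, we can take sets of cardinality $0,1,\dots,k$. Every open manifold has at least one end, so this proves Theorem~\ref{intro:thm:two} and the first two assertions of the corollary. Finally, the space of ends is compact and metrizable. If it is uncountable, it contains a Cantor set. It then contains the pairwise non-homeomorphic compact ordinal spaces $\omega^\alpha+1$ for all countable ordinals $\alpha$.
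\end{proof}

\end{document}
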